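# Optimal adaptive finite elements of every degree for the p-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal convergence rates of adaptive finite element methods for the $p$-Laplacian have been known for piecewise linear elements only. We prove them for Lagrange elements of every degree in two and three dimensions. For each degree and all $p$ outside an explicit finite set, the residual estimator is reliable and efficient in the natural distance, and the standard adaptive loop converges linearly and with optimal rates. For the remaining $p$ the same holds after adding one computable term to both the estimator and the error. An example shows that without this term reliability can fail. The proof requires that $p$-harmonic polynomials in $\mathbb R^3$ are affine for $p\ne2$. We prove this, which answers a question of Lewis in dimension three.

## 1. Introduction

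Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. Let $1<p<\infty$, $p'=p/(p-1)$ and $f\in L^{p'}(\Omega)$. Let $u$ minimize $J(v)=\int_\Omega(|\nabla v|^p/p-fv)$ over $W_0^{1,p}(\Omega)$. Put $A(Q)=|Q|^{p-2}Q$ and $F(Q)=|Q|^{(p-2)/2}Q$. Errors are measured in the squared natural distance
$$D_\omega(v,w)=\|F(\nabla v)-F(\nabla w)\|_{L^2(\omega)}^2,\qquad D=D_\Omega .$$

### Known results

For piecewise linear elements, Diening and Kreuzer [DK] found a reliable and efficient residual estimator and proved linear convergence. Belenki, Diening and Kreuzer [BDK] proved optimal rates. Storn [S] bounded the error by elementwise best errors plus data oscillation. These proofs use that the discrete gradient is constant on each element.

For degree $k\ge2$ there are convergence results without rates, for example [CT]. There are also duality-gap estimators, which are efficient relative to the sum of the primal and dual errors [GO]. To my knowledge, neither linear convergence nor optimal rates have been proved for any $k\ge2$ and $p\neq2$. Even for non-degenerate quasilinear problems, the recent convergence analysis in [BGLP] is restricted to $k=1$. For the $p$-Laplacian there is the further difficulty that the weight $|\nabla u_h|^{p-2}$ can vanish or blow up inside an element.

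This difficulty leads to a question of Lewis [L]: is every $p$-harmonic polynomial affine when $p\ne2$? The answer is known to be yes in the following cases:

- $d=2$, or degree two [L];
- degree three [T];
- degree four, and degree five when $d=3$ [LV];
- $d\ge3$ and $p\ge d-1/13$ [MS].

### Setting

Let $\mathbb T$ be the set of conforming newest-vertex-bisection refinements of an initial mesh $\mathcal T_0$ that satisfies the matching condition of [St2]. These meshes are uniformly shape regular. For $T\in\mathcal T\in\mathbb T$, let $h_T=|T|^{1/d}$, let $\mathcal N(T)$ be the set of elements meeting $T$, and let $\omega_T$ be their union. For $\mathcal S\subset\mathcal T$ put $\mathcal N(\mathcal S)=\bigcup_{T\in\mathcal S}\mathcal N(T)$. We write $\langle g\rangle_S$ for the mean of $g$ over $S$, and $[\cdot]$ for the jump across a face with normal $\mathbf n$.

Fix integers $k\ge1$ and $r\ge0$. Let $V(\mathcal T)\subset W^{1,p}_0(\Omega)$ be the Lagrange space of degree $k$, and let $u_{\mathcal T}$ minimize $J$ over it. Let $f_T$ be the $L^2(T)$-projection of $f$ onto $\mathbb P_r$. The usual choices are $r=k-2$ and $r=k-1$. Constants in $\lesssim$ and $\approx$ depend only on $d,p,k,r,\mathcal T_0$.

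For a *shift* $a\ge0$ define
$$\varphi_a(t)=\int_0^t(a+\tau)^{p-2}\tau\,d\tau,\qquad \psi_a(t)=\int_0^t(a^{p-1}+\tau)^{p'-2}\tau\,d\tau .$$
For a piecewise polynomial $v$ put
$$a_T=\max_T|\nabla v|,\qquad b_T=\min_T|\nabla v|,\qquad \delta_T=(a_T-2b_T)_+ .$$
With $\gamma$ running over the faces of $T$ that are not contained in $\partial\Omega$, define
$$R_T(v)=h_T\big\langle|f_T+\operatorname{div}A(\nabla v)|\big\rangle_T+\sum_\gamma\big\langle|[A(\nabla v)]\cdot\mathbf n|\big\rangle_\gamma ,$$
$$\eta_T(v)^2=|T|\,\psi_{a_T}(R_T(v))+\int_T\psi_{a_T}(h_T|f-f_T|),\qquad \eta(\mathcal T)^2=\sum_{T\in\mathcal T}\eta_T(u_{\mathcal T})^2 .$$
The data oscillation, the local total error and the best *discontinuous* approximation error are
$$\operatorname{osc}_T=\int_T\psi_{|\nabla u|}(h_T|f-f_T|),\qquad e_T(v)=D_T(u,v)+\operatorname{osc}_T,\qquad E(\mathcal T)=\sum_{T\in\mathcal T}\inf_{v\in\mathbb P_k}e_T(v).$$

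**Algorithm.** Fix $\theta\in(0,1]$. For $\ell=0,1,\dots$:

1. Compute $u_\ell=u_{\mathcal T_\ell}$ and $\eta_\ell=\eta(\mathcal T_\ell)$.
2. Choose $\mathcal M_\ell\subset\mathcal T_\ell$ of minimal cardinality with $\sum_{T\in\mathcal M_\ell}\eta_T(u_\ell)^2\ge\theta\eta_\ell^2$.
3. Let $\mathcal T_{\ell+1}$ be the coarsest conforming refinement of $\mathcal T_\ell$ in which all elements of $\mathcal M_\ell$ are bisected.

### New results

Call $p$ *resonant* if $p-1=i/j$ for some integers $1\le i\le r+1$ and $1\le j\le k-1$. There are finitely many such $p$. For $k=2$ and $r=0$, the only one is the classical linear case $p=2$.

**Theorem 1.** *Let $d\in\{2,3\}$ and let $p$ be non-resonant.*

*(a) For all $T\in\mathcal T\in\mathbb T$,*
$$\eta(\mathcal T)^2\approx\sum_{K\in\mathcal T}e_K(u_{\mathcal T})\approx E(\mathcal T),\qquad \eta_T(u_{\mathcal T})^2\lesssim\sum_{K\in\mathcal N(T)}e_K(u_{\mathcal T}).$$

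*(b) For every $\theta$ there are $C$ and $\varrho<1$ with $\eta_{\ell+n}\le C\varrho^n\eta_\ell$ for all $\ell,n\ge0$.*

*(c) There is $\theta_*>0$ such that, for $\theta\le\theta_*$ and every $s>0$,*
$$\sup_\ell\,(\#\mathcal T_\ell-\#\mathcal T_0+1)^s\eta_\ell\le C_{s,\theta}\,\mathbb A_s,\qquad \mathbb A_s:=\sup_{N\ge0}\,(N+1)^s\min_{\#\mathcal T-\#\mathcal T_0\le N}E(\mathcal T)^{1/2}.$$

*No constant depends on $f$.*

For the remaining cases let $\kappa_T(v)=|T|\varphi_{a_T}(\delta_T)$. This term vanishes unless $|\nabla v|$ varies by more than a factor two on $T$.

**Theorem 2.** *For all $d\ge2$ and $1<p<\infty$, statements (a)–(c) hold if $\eta_T^2$ and $e_T$ are replaced everywhere, including in the algorithm, by*
$$\hat\eta_T^2=\eta_T^2+\kappa_T,\qquad \hat e_T=e_T+\kappa_T .$$
*If $d\le3$ and $p\ne2$, then for all $v\in\mathbb P_k$*
$$\kappa_T(v)\lesssim D_T(u,v)+\chi_T\int_T(h_T|f|)^{p'},\tag{1}$$
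*where $\chi_T=1$ if $\operatorname{ess\,sup}_T|\nabla u|>\frac32\operatorname{ess\,inf}_T|\nabla u|$, and $\chi_T=0$ otherwise.*

**Theorem 3.** *Let $1<p<\infty$ and $p\ne2$. Every real $p$-harmonic polynomial on $\mathbb R^3$ is affine.*

For resonant $p\neq2$, optimality is thus proved for an error that contains an extra term, bounded as in (1). I do not claim optimality for the smaller quantity $E$ in that case. Section 8 shows that Theorem 1(a) can fail for resonant $p$. Discrete problems and integrals are assumed to be evaluated exactly.

### Method

The comparison with $E(\mathcal T)$ uses the key idea of Storn's nonlinear version [S] of Gudi's medius analysis [Gu]. Changing the shift between neighbouring elements costs the full jump of the gradient. By monotonicity, this jump is controlled either by its tangential part or by the normal jump of the flux. Both of these are bounded by the error.

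Lemma 6 extends this alternative to higher degree. For $k\ge2$ the shift must also be changed *inside* an element, at cost $\kappa_T$. Theorem 3 shows that, for non-resonant $p$, the residual controls this cost too.

## 2. Tools

We use the following standard facts [DE, DK]. The functions $\varphi_a,\psi_a$ are convex and doubling, uniformly in $a$. They satisfy
$$\varphi_a(t)\approx(a+t)^{p-2}t^2,\qquad \psi_a(t)\approx(a^{p-1}+t)^{p'-2}t^2,$$
and Young's inequality $t_1t_2\le\varepsilon\varphi_a(t_1)+C_\varepsilon\psi_a(t_2)$. For $P,Q\in\mathbb R^d$,
$$|F(P)-F(Q)|^2\approx(A(P)-A(Q))\cdot(P-Q)\approx\varphi_{|Q|}(|P-Q|)\approx\psi_{|Q|}(|A(P)-A(Q)|).\tag{2}$$
If $u_*$ minimizes $J$ over a closed subspace containing $v$, then
$$J(v)-J(u_*)\approx D(v,u_*).\tag{3}$$

For $0\le a\le M$, the formulas above give
$$\begin{gathered}\varphi_a(M)\approx\psi_a(M^{p-1})\approx M^p,\qquad \psi_a(t)\lesssim t^{p'}+Mt,\\ \varphi_a(t)+M^p\approx t^p+M^p,\qquad\psi_a(t)+M^p\approx t^{p'}+M^p.\end{gathered}\tag{4}$$

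We call shifts $a,b$ *exchangeable at cost $\Lambda$* if $\varphi_a+\Lambda\approx\varphi_b+\Lambda$ and $\psi_a+\Lambda\approx\psi_b+\Lambda$. Comparable shifts are exchangeable at cost $0$. By (4), shifts in $[0,M]$ are exchangeable at cost $M^p$. Distinguishing whether or not $a$ and $b$ agree within a factor two, we see that any $a,b$ are exchangeable at cost $\varphi_b(|a-b|)$.

We also use the following fact.

**(P)** Given two scalar or vector polynomials of bounded degree on a shape-regular simplex $S$, there is a ball in $S$ of radius $\approx\operatorname{diam}S$ on which each has modulus $\gtrsim$ its maximum over $S$.

Indeed, $\max|P_1||P_2|\gtrsim\max|P_1|\max|P_2|$ by compactness, and Markov's inequality provides the ball.

Call $T$ *tame* for $v$ if $a_T<4b_T$. If $T$ is not tame, then $\delta_T\ge a_T/2$, so $\kappa_T\approx|T|a_T^p$.

**Lemma 4.** *Let $v\in\mathbb P_k$.*

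*(i) For $x\in T$, the shifts $|\nabla v(x)|$ and $a_T$ are exchangeable at cost $\kappa_T(v)/|T|$. For every $w\in W^{1,p}(T)$,*
$$|T|\psi_{a_T}\big(\langle|A(\nabla v)-A(\nabla w)|\rangle_T\big)+|T|\varphi_{a_T}\big(\langle|\nabla(v-w)|\rangle_T\big)\lesssim D_T(v,w)+\kappa_T(v).$$

*(ii) For $w\in\mathbb P_k$, the shifts $a_T(v)$ and $a_T(w)$ are exchangeable at cost $D_T(v,w)/|T|$. Moreover $\kappa_T(v)\lesssim\kappa_T(w)+D_T(v,w)$.*

*(iii) $A(\nabla v)\in W^{1,1}(T)$ and $h_T\langle|\operatorname{div}A(\nabla v)|\rangle_T\lesssim a_T^{p-1}$.*

*Proof.* (i) If $T$ is tame, the shifts are comparable. Otherwise use (4) with $M=a_T$. The estimate then follows from Jensen's inequality and (2).

(ii) Let $t=\max_T|\nabla(v-w)|$. By (P) and (2), $|T|\varphi_{a_T(w)}(t)\lesssim D_T(v,w)$. Both claims follow, because $|a_T(v)-a_T(w)|\le t$ and $|\delta_T(v)-\delta_T(w)|\le3t$.

(iii) On a line parallel to an axis, $\nabla v$ either vanishes identically or has finitely many zeros. Away from these zeros, the derivative of the continuous function $A(\nabla v)$ along the line is $\lesssim|\nabla v|^{p-2}\sum_i|g_i'|$, where $g_i=\partial_iv$. For $p\ge2$, Markov's inequality shows that its integral over the part of the line in $T$ is $\lesssim a_T^{p-1}$. For $p<2$ we bound it by $\sum_i|g_i|^{p-2}|g_i'|$, omitting the $g_i$ that vanish identically. The same bound follows, since each $g_i$ has at most $k$ intervals of monotonicity. Now integrate over the lines. ∎

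The residuals are not polynomials, so we need an inverse estimate for them. General estimates of this kind appear in [FN]. We give a direct proof.

**Lemma 5.** *Let $S$ be an element or a face, of diameter $h$, and fix $\beta\in\mathbb R$. Let $g=\Gamma_1^\beta Q_1+\Gamma_2^\beta Q_2$, where $\Gamma_i,Q_i$ are real polynomials of bounded degree and $0<\max_S\Gamma_i\le16\min_S\Gamma_i$. Then $S$ contains a ball of radius $\approx h$ on which $|g|\ge\frac12\max_S|g|$. In particular, $\max_S|g|\approx\langle|g|\rangle_S$.*

*Proof.* It suffices to show $h\max_S|\nabla g|\lesssim\max_S|g|$, with the gradient taken along $S$. From each point of $S$ start $\dim S$ segments in $S$ of length $\approx h$ with uniformly independent directions. So we may assume $S=[0,1]$. After relabelling and rescaling, we may also assume $\max\Gamma_i=\max|Q_1|=1$. Put $m=\max_{[0,1]}|g|$.

There is $\rho\approx1$ such that $\operatorname{Re}\Gamma_i\ge1/32$ and $|\Gamma_i|\le2$ on $U=\{z\in\mathbb C:\operatorname{dist}(z,[0,1])<\rho\}$. Thus $g$ is holomorphic on $U$. The function $H=g/(\Gamma_1^\beta Q_1)$ satisfies
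$$H'=\Gamma_1^{-\beta-1}\Gamma_2^{\beta-1}Q_1^{-2}R$$
with a real polynomial $R$ of bounded degree. By (P), there is an interval $I\subset[0,1]$ of length $\approx1$ on which $|Q_1|\gtrsim1$ and $|R|\gtrsim\max_{[0,1]}|R|$. On $I$ we have $|H|\lesssim m$, and $H'$ does not change sign. Integrating $H'$ over $I$ gives $\max_{[0,1]}|R|\lesssim m$. Hence $|R|\lesssim m$ on $U$.

Since $Q_1$ has boundedly many zeros, we can choose $x_0\in I$ and $\rho'\in(\rho/2,\rho)$ such that the segment $[x_0,x_0+i\rho']$ and the curve $\{\operatorname{dist}(z,[0,1])=\rho'\}$ have distance $\gtrsim1$ from all of them. Factoring $Q_1$ shows that $|Q_1|\gtrsim1$ on the segment and the curve. Integrating $H'$ from $x_0$ gives $|H|\lesssim m$, and hence $|g|\lesssim m$, on the curve. Cauchy's estimate gives $|g'|\lesssim m$ on $[0,1]$. ∎

Put $\alpha=(p-2)/2$ and $\Gamma=\nabla v\cdot\nabla v$. Where $\Gamma>0$,
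$$A(\nabla v)=\Gamma^\alpha\nabla v,\qquad \operatorname{div}A(\nabla v)=\Gamma^{\alpha-1}\mathcal Lv,\qquad \mathcal Lv:=\Gamma\Delta v+\alpha\nabla v\cdot\nabla\Gamma.\tag{5}$$
So Lemma 5 applies to the residual on a tame element and to the flux jump between tame elements.

## 3. The patch lemma

Let $v$ be piecewise $\mathbb P_k$ on $\mathcal T$, not necessarily continuous, with gradients taken elementwise. Put $\operatorname{Res}_v(\zeta)=\int_\Omega(f\zeta-A(\nabla v)\cdot\nabla\zeta)$ and $\|\zeta\|_K=\operatorname{ess\,sup}_K(|\nabla\zeta|+|\zeta|/h_K)$. Suppose that numbers $Z_K,W_K\ge0$ satisfy:

- **(H1)** $|\operatorname{Res}_v(\zeta)|\lesssim\sum_K|K|Z_K\|\zeta\|_K$ for all Lipschitz $\zeta$ vanishing on $\partial\Omega$.
- **(H2)** On each interior face $K\cap K'$, the tangential part of $[\nabla v]$ has modulus $\lesssim W_K+W_{K'}$.

Define
$$B_K=\kappa_K+|K|\psi_{a_K}(Z_K)+|K|\varphi_{a_K}(W_K)+\int_K\psi_{a_K}(h_K|f-f_K|),$$
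$$\bar B_T=\sum_{K\in\mathcal N(T)}B_K,\qquad M_T=\max_{K\in\mathcal N(T)}a_K .$$

**Lemma 6.** *The following hold for all $T\in\mathcal T$.*

*(a) Either every $K\in\mathcal N(T)$ is tame with $a_K\approx M_T$, or $|T|M_T^p\lesssim\bar B_T$. In both cases, the shifts $a_K$ for $K\in\mathcal N(T)$ and $|\nabla v(x)|$ for $x\in\omega_T$ are all exchangeable at cost $\bar B_T/|T|$.*

*(b) $\hat\eta_T(v)^2\lesssim\bar B_T$.*

*(c) There are numbers $\bar Y_T\geq0$ with $|T|\psi_{a_T}(\bar Y_T)\lesssim\bar B_T$ such that, for all $w\in W_0^{1,p}(\Omega)$,*
$$|\operatorname{Res}_v(w)|\lesssim\sum_T\int_T(\bar Y_T+h_T|f-f_T|)\,(|\nabla w|+|w|/h_T).$$

*Proof. Step 1: residual bounds.* Let $\sigma=A(\nabla v)$ on tame elements and $\sigma=0$ on the others. Put $g_K=f_K+\operatorname{div}\sigma|_K$, $g_\gamma=[\sigma]\cdot\mathbf n$ and
$$Y_K=Z_K+h_K\langle|f-f_K|\rangle_K+\max_K|A(\nabla v)-\sigma| .$$
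The last term is $0$ if $K$ is tame and $a_K^{p-1}$ otherwise. Hence $|K|\psi_{a_K}(Y_K)\lesssim B_K$ by Jensen's inequality and (4). Integration by parts gives
$$\operatorname{Res}_v(w)=\sum_K\int_K\big((f-f_K)w+(\sigma-A(\nabla v))\cdot\nabla w+g_Kw\big)-\sum_\gamma\int_\gamma g_\gamma w.\tag{6}$$
By (H1), therefore,
$$\Big|\sum_K\int_Kg_K\zeta-\sum_\gamma\int_\gamma g_\gamma\zeta\Big|\lesssim\sum_K|K|Y_K\|\zeta\|_K .$$
Lemma 5 applies to every $g_K$ and $g_\gamma$. First take for $\zeta$ a bump function on the ball that it provides for $g_K$. Then, for $\gamma=K\cap K'$, take a bump of radius $\approx h_K$ in $K\cup K'$ whose trace is supported in the ball provided for $g_\gamma$. This yields
$$h_K\max_K|g_K|\lesssim Y_K,\qquad \max_\gamma|g_\gamma|\lesssim Y_K+Y_{K'}.\tag{7}$$
Put $\bar Y_T=\sum_{K\in\mathcal N(T)}Y_K$. Using Lemma 4(iii) on elements that are not tame, we obtain
$$\max_\gamma|[A(\nabla v)]\cdot\mathbf n|\lesssim Y_K+Y_{K'},\qquad R_T(v)\lesssim\bar Y_T.\tag{8}$$

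*Step 2: proof of (a).* Call $K\in\mathcal N(T)$ *defective* if it is not tame, or if it has a face neighbour $K'\in\mathcal N(T)$ with $a_K>8a_{K'}$. Since $\Omega$ is Lipschitz, $\mathcal N(T)$ is connected through faces. So the first alternative holds if no element is defective.

Otherwise take a shortest chain of face neighbours in $\mathcal N(T)$ from an element attaining $M_T$ to a defective element $K$. Each step loses at most a factor $8$, so $a:=a_K\approx M_T$. If $K$ is not tame, then $|K|a^p\approx\kappa_K\le B_K$, as required.

If $K$ is tame, let $P$ and $Q$ be the gradients of $v|_K$ and $v|_{K'}$ at a point of the common face. Then $a/4\le|P|\le a$ and $|Q|\le a/8$. As in [S], we split $P-Q$ into its normal and tangential parts. By (2), (8) and (H2),
$$a^p\lesssim(A(P)-A(Q))\cdot(P-Q)\lesssim a\,(Y_K+Y_{K'})+a^{p-1}(W_K+W_{K'}).$$
Thus $a^{p-1}\lesssim Y_L$ or $a\lesssim W_L$ for some $L\in\{K,K'\}$. Since $a_L\le a$, (4) gives $|L|a^p\lesssim B_L$ in both cases. This is the second alternative. Exchangeability follows from comparability in the first alternative and from (4) in the second.

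*Step 3.* By (a), $|T|\psi_{a_T}(\bar Y_T)\lesssim\sum_{K\in\mathcal N(T)}|K|\psi_{a_K}(Y_K)+\bar B_T\lesssim\bar B_T$. Now (b) follows from (8). Part (c) follows from (6), (7) and the $L^1$ trace inequality. ∎

If $v\in V(\mathcal T)$, we may take $W_K=0$. By Lemma 4(iii) we may integrate by parts elementwise. So (H1) holds with
$$Z_K(v):=R_K(v)+h_K\langle|f-f_K|\rangle_K,\qquad\text{and then}\quad B_K\lesssim\hat\eta_K(v)^2.\tag{9}$$

## 4. Properties of the estimator

Write $\hat\eta(v;\mathcal S)^2=\sum_{T\in\mathcal S}\hat\eta_T(v)^2$.

**Lemma 7 (stability).** *For $v,w\in V(\mathcal T)$,*
$$\hat\eta_T(v)^2\lesssim\hat\eta(w;\mathcal N(T))^2+D_{\omega_T}(v,w).$$

*Proof.* For $v$, hypotheses (H1) and (H2) hold with $Z_K=Z_K(w)+\langle|A(\nabla v)-A(\nabla w)|\rangle_K$ and $W_K=0$. Lemma 4(i) and (ii) give $B_K\lesssim\hat\eta_K(w)^2+D_K(v,w)$. Apply Lemma 6(b). ∎

**Lemma 8 (reliability).** *We have $D(u,u_{\mathcal T})\lesssim\hat\eta(\mathcal T)^2$. If $\mathcal T_*$ refines $\mathcal T$ and $\mathcal R=\mathcal N(\mathcal N(\mathcal T\setminus\mathcal T_*))\subset\mathcal T$, then*
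$$D(u_{\mathcal T_*},u_{\mathcal T})\lesssim\hat\eta(u_{\mathcal T};\mathcal R)^2 .$$

*Proof.* Let $v=u_{\mathcal T}$, $z=u_{\mathcal T_*}-v$ and $w=z-\Pi z$, where $\Pi$ is the Scott–Zhang projection onto $V(\mathcal T)$. Then $w$ vanishes on all elements outside $\mathcal S=\mathcal N(\mathcal T\setminus\mathcal T_*)$. By [DR, Section 4], uniformly in $a\ge0$,
$$\int_T\varphi_a(|\nabla w|+|w|/h_T)\lesssim\int_{\omega_T}\varphi_a(|\nabla z|).$$
We use (2), the discrete equations, Lemma 6(c) with the choice (9), and Young's inequality:
$$D(u_{\mathcal T_*},v)\approx\operatorname{Res}_v(z)=\operatorname{Res}_v(w)\le\sum_{T\in\mathcal S}\Big(C_\varepsilon\bar B_T+\varepsilon\int_{\omega_T}\varphi_{a_T}(|\nabla z|)\Big).$$
By Lemma 6(a) and (2), the last integral is $\lesssim D_{\omega_T}(u_{\mathcal T_*},v)+\bar B_T$. Choose $\varepsilon$ small and absorb. The same argument with $u$ in place of $u_{\mathcal T_*}$ and $\mathcal S=\mathcal T$ proves the first claim. ∎

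**Proof of (a) in Theorem 2.** The shifts $|\nabla u(x)|$ and $|\nabla v(x)|$ are exchangeable at cost $|F(\nabla u(x))-F(\nabla v(x))|^2$. Together with Lemma 4(i), this gives
$$\hat e_K(v)\approx D_K(u,v)+\kappa_K(v)+\int_K\psi_{a_K}(h_K|f-f_K|)\qquad(v\in\mathbb P_k).\tag{10}$$

Let $v$ be any piecewise $\mathbb P_k$ function. Adding a constant on each element changes neither $\hat e_K$ nor $\hat\eta_K$, so assume $\langle u-v\rangle_K=0$ for all $K$. Take
$$Z_K=\langle|A(\nabla u)-A(\nabla v)|\rangle_K,\qquad W_K=\langle|\nabla(u-v)|\rangle_K .$$
Then (H1) holds. Set $[v]=v$ on boundary faces. Norm equivalence and the trace and Poincaré inequalities give, on every face,
$$\max_\gamma|[v]|\lesssim\langle|[v-u]|\rangle_\gamma\lesssim\sum_{K\supset\gamma}h_KW_K.\tag{11}$$
Markov's inequality on $\gamma$ now gives (H2). By Lemma 4(i) and (10), $B_K\lesssim\hat e_K(v)$.

Applied to $u_{\mathcal T}$, Lemma 6(b) gives the local estimate in (a). With Lemma 8 and (10), we get $\hat\eta(\mathcal T)^2\approx\sum_K\hat e_K(u_{\mathcal T})$.

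For general $v$, define $v_c\in V(\mathcal T)$ by averaging the values of $v$ at the interior Lagrange nodes. By (11), $\max_T|\nabla(v-v_c)|\lesssim\sum_{K\in\mathcal N(T)}W_K$; compare [V] for $p=2$. Hence $D_T(v,v_c)\lesssim\bar B_T$ by (2) and Lemma 6(a). By (3),
$$D(u,u_{\mathcal T})\lesssim D(u,v_c)\lesssim\sum_K\hat e_K(v).$$
Lemma 4(ii) gives $\kappa_K(u_{\mathcal T})\lesssim\kappa_K(v)+D_K(u,v)+D_K(u,u_{\mathcal T})$. Thus $\sum_K\hat e_K(u_{\mathcal T})\lesssim\sum_K\hat e_K(v)$. Take the infimum over $v$. The reverse inequality is trivial. ∎

The next lemma replaces the usual estimator reduction. Let $w\in V(\mathcal T)$, and let $K$ be a descendant of $T\in\mathcal T$, that is, a simplex obtained from $T$ by $n\ge0$ bisections. Then $\hat\eta_K(w)$ has the same value in every refinement of $\mathcal T$ that contains $K$.

**Lemma 9 (summability).** *Summing over all descendants $K$ of $T$, of all generations,*
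$$\sum_K\hat\eta_K(w)^2\lesssim\hat\eta(w;\mathcal N(T))^2 .$$

*Proof.* Fix a generation $n$ and put $\lambda=2^{-n/d}=h_K/h_T$. It suffices to bound the sum over this generation by $C\lambda\,\hat\eta(w;\mathcal N(T))^2$.

For any $q\in\mathbb P_r$ we have $\max_K|f_K-q|\lesssim\langle|f-q|\rangle_K$. By Jensen's inequality,
$$\hat\eta_K(w)^2\lesssim\int_K\psi_{a_K}(\lambda h_T|f-q|)+|K|\psi_{a_K}(t_K)+|K|\psi_{a_K}(j_K)+\kappa_K.\tag{12}$$
Here $t_K=\lambda h_T\langle|q+\operatorname{div}A(\nabla w)|\rangle_K$, and $j_K$ is the largest modulus of the normal flux jump on the faces of $K$.

We have $j_K=0$ unless $K$ touches $\partial T$, and such $K$ have total volume $\lesssim\lambda|T|$. Moreover $\delta_K\le\delta_T$, and Markov's inequality on $T$ gives
$$\delta_K>0\ \Longrightarrow\ a_K<2(a_K-b_K)\lesssim\lambda a_T.\tag{13}$$
We apply Lemma 6(a) to $w$ with the choice (9).

*First alternative.* Here $a_K\approx a_T$. Take $q=f_T$. Lemma 5 gives $t_K\lesssim\lambda R_T$ and $j_K\lesssim R_T$. Since $\psi_a(\lambda t)\le\lambda\psi_a(t)$, the first three terms in (12) sum to $\lesssim\lambda\eta_T(w)^2$. By (13), all $\kappa_K$ vanish unless $\lambda\gtrsim1$. In that case they sum to $\lesssim\kappa_T\lesssim\lambda\kappa_T$.

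*Second alternative.* With $M=M_T$ we have $|T|M^p\lesssim\hat\eta(w;\mathcal N(T))^2$. Take $q=0$. Lemma 4(iii) gives $h_T\max_T|f_T|\lesssim R_T+M^{p-1}$. So by (4),
$$I:=\int_T(h_T|f|)^{p'}\lesssim\eta_T(w)^2+|T|M^p .$$
We bound the sums of the four terms in (12) in turn.

- By (4) and Young's inequality, the first terms sum to $\lesssim\lambda(I+|T|M^p)$.
- Lemma 4(iii) on $K$ gives $t_K\lesssim M^{p-1}$, so $\psi_{a_K}(t_K)\lesssim Mt_K$. By Lemma 4(iii) on $T$, the second terms sum to $\lesssim\lambda|T|M^p$.
- Since $j_K\lesssim M^{p-1}$, the third terms sum to $\lesssim\lambda|T|M^p$.
- By (13), the fourth terms sum to $\lesssim\lambda^p|T|M^p$. ∎

Lemma 7 on $\mathcal T_*$, together with Lemmas 8 and 9, gives
$$\hat\eta(\mathcal T_*)\lesssim\hat\eta(\mathcal T)\qquad\text{whenever }\mathcal T_*\text{ refines }\mathcal T.\tag{14}$$

## 5. Linear convergence and optimal rates

**Proof of (b) in Theorem 2.** Let $\ell\le j<\ell+L$, and let $\mathcal N_j$ denote neighbourhoods in $\mathcal T_j$. The marking criterion, Lemma 7 on $\mathcal T_j$, (3) and the monotonicity of the energies give
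$$\theta\hat\eta_j^2\lesssim\hat\eta(u_\ell;\mathcal N_j(\mathcal M_j))^2+J(u_\ell)-J(u_{\ell+L}).$$

A fixed simplex $K$ belongs to $\mathcal N_j(\mathcal M_j)$ for boundedly many $j$. Indeed, each such $j$ yields a marked simplex that touches $K$ and has comparable size. The bisection forest contains boundedly many such simplices, and each is marked at most once.

Sum over $j$, and use Lemma 9 on the right and (14) on the left. With a constant $C_1$ that depends on $\theta$ but not on $L$,
$$\hat\eta_{\ell+L}^2\le\frac{C_1}L\hat\eta_\ell^2+C_1\big(J(u_\ell)-J(u_{\ell+L})\big).$$
Fix $L\ge2C_1$ and put $X_\ell=\hat\eta_\ell^2+C_1(J(u_\ell)-J(u))$. Then $X_{\ell+L}\le X_\ell-\frac12\hat\eta_\ell^2$. By (3) and Lemma 8, $X_\ell$ is comparable to $\hat\eta_\ell^2$. So $X_\ell$ contracts by a fixed factor every $L$ steps. Together with (14), this proves (b). ∎

**Proof of (c) in Theorem 2.** We follow [St1, CKNS] and use two properties of bisection:

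- Any $\mathcal T,\mathcal T'\in\mathbb T$ have a common refinement with at most $\#\mathcal T+\#\mathcal T'-\#\mathcal T_0$ elements [CKNS].
- $\#\mathcal T_\ell-\#\mathcal T_0\lesssim\sum_{j<\ell}\#\mathcal M_j$ [BDD, St2].

Let $\mathcal T_*$ refine $\mathcal T_j$, and let $\mathcal R$ be as in Lemma 8. The elements of $\mathcal T_j\setminus\mathcal R$ belong to $\mathcal T_*$. Applying Lemma 7 on $\mathcal T_*$ to them, and then Lemma 8, we get
$$\hat\eta_j^2\le C_2\big(\hat\eta(\mathcal T_*)^2+\hat\eta(u_j;\mathcal R)^2\big).$$
Put $\theta_*=1/(2C_2)$. If $\hat\eta(\mathcal T_*)^2\le\theta_*\hat\eta_j^2$, then $\mathcal R$ satisfies the marking criterion for every $\theta\le\theta_*$. In that case
$$\#\mathcal M_j\le\#\mathcal R\lesssim\#\mathcal T_*-\#\mathcal T_j.\tag{15}$$

We may assume $\mathbb A_s<\infty$ and $\hat\eta_\ell>0$. Then $\hat\eta_j>0$ for $j\le\ell$ by (14). For $\varepsilon>0$, the definition of $\mathbb A_s$ and part (a) give a mesh $\mathcal T'$ with
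$$\hat\eta(\mathcal T')\lesssim\varepsilon\hat\eta_j,\qquad\#\mathcal T'-\#\mathcal T_0\le(\mathbb A_s/(\varepsilon\hat\eta_j))^{1/s}.$$
Let $\mathcal T_*$ be the common refinement of $\mathcal T'$ and $\mathcal T_j$. For a small fixed $\varepsilon$, (14) shows that (15) applies. Hence $\#\mathcal M_j\le C_s(\mathbb A_s/\hat\eta_j)^{1/s}$. Summing over $j<\ell$ and using (b),
$$\#\mathcal T_\ell-\#\mathcal T_0\le C_{s,\theta}(\mathbb A_s/\hat\eta_\ell)^{1/s}.$$
Since also $\hat\eta_\ell\lesssim\hat\eta_0\lesssim\mathbb A_s$, part (c) follows. ∎

## 6. Proof of Theorem 3

This section is independent of the preceding ones, apart from (5). We have $\alpha>-\frac12$ and $\alpha\ne0$.

A *solution* is a complex polynomial $v$ on $\mathbb C^2$ or $\mathbb C^3$ with $\mathcal Lv=0$, where the dot product is extended bilinearly. The equation is invariant under complex orthogonal maps. A *critical point* is a complex zero of $\nabla v$. A vector $x$ is *isotropic* if $x\cdot x=0$.

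A real $p$-harmonic polynomial is a solution, and so is its top-degree part. It therefore suffices to exclude real homogeneous solutions of degree $m\ge2$ on $\mathbb C^3$. We show that the origin would be the only critical point of such a solution, and that this is impossible.

**Step 1. A solution has no isolated critical point.**

Let the dimension be $n\in\{2,3\}$. At an isolated critical point, $\partial_1v,\dots,\partial_nv$ form a system of parameters in the ring of holomorphic germs, and hence a regular sequence. Let $\mathfrak J$ be the ideal they generate. Regular sequences are quasi-regular: if a homogeneous form with coefficients in the ring vanishes on the sequence, then its coefficients lie in $\mathfrak J$ [M, Theorems 16.2 and 17.4].

The equation reads
$$\sum_{i,j}\big(\delta_{ij}\Delta v+2\alpha\,\partial_i\partial_jv\big)\,\partial_iv\,\partial_jv=0 .$$
Hence $\delta_{ij}\Delta v+2\alpha\,\partial_i\partial_jv\in\mathfrak J$ for all $i,j$. Taking the trace gives $\Delta v\in\mathfrak J$, since $n+2\alpha>0$. So all second derivatives lie in $\mathfrak J$.

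Let $o\ge1$ be the least vanishing order of the $\partial_iv$ at the point. Every element of $\mathfrak J$ vanishes to order at least $o$. But some second derivative vanishes to order exactly $o-1$, a contradiction.

**Step 2. A solution cannot have the local form $v=\ell^ag$ with $a\ge2$ and holomorphic $\ell,g$ at a point where $\ell=0$, $g\ne0$ and $\nabla\ell\cdot\nabla\ell\ne0$.**

Absorb a root of $g$ into $\ell$. Then
$$\mathcal L(\ell^a)=a^3(a-1)(1+2\alpha)(\nabla\ell\cdot\nabla\ell)^2\,\ell^{3a-4}+O(\ell^{3a-3}),$$
which is not identically zero.

From now on we use the coordinates $z=x_1+ix_2$, $w=x_1-ix_2$, $y=x_3$. In them,
$$\nabla g_1\cdot\nabla g_2=2(\partial_zg_1\partial_wg_2+\partial_wg_1\partial_zg_2)+\partial_yg_1\partial_yg_2,\qquad\Delta=4\partial_z\partial_w+\partial_y^2 .$$

**Step 3. Let $g(z,w)\ne0$ be a solution on $\mathbb C^2$ with no terms of degree $\le1$. If $g$ is homogeneous for some positive integer weights on $z,w$, then $g=cz^a$ or $g=cw^a$.**

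For $a,b\ge1$ we compute
$$\mathcal L(z^aw^b)=8ab\,\big(2ab+\alpha(4ab-a-b)\big)\,z^{3a-2}w^{3b-2}.$$
This is nonzero, because $0<4ab-a-b<4ab$ and $\alpha>-\frac12$.

Suppose that $g$ is not a pure power. If $z$ divides $g$, then the term of $g$ of lowest order in $z$ is $cz^aw^b$ with $a,b\ge1$. This term is itself a solution, because every term of the planar operator $\mathcal L$ contains exactly two $z$-derivatives. That contradicts the computation. So $z$ does not divide $g$, and likewise $w$ does not.

It follows that $g=c\prod_l(z^i-c_lw^j)$ for some $i,j\ge1$ and $c_l\ne0$. Each factor $\ell$ satisfies $\nabla\ell\cdot\nabla\ell=4\,\partial_z\ell\,\partial_w\ell\ne0$ at its zeros other than the origin. By Step 2, the $c_l$ are distinct. By the weighted Euler identity, all critical points lie in $\{g=0\}$. Hence the origin is the only critical point, which contradicts Step 1.

**Step 4. Let $v\ne0$ be a homogeneous solution on $\mathbb C^3$ of degree $\ge2$, with a critical point at $e=(z,w,y)=(0,0,1)$. Then $v=z^av_1$ or $v=w^av_1$, where $a\ge2$ and $v_1$ is a polynomial with $v_1(e)\ne0$.**

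By Euler's identity $v(e)=0$, so $v(z,w,1)$ has no terms of degree $\le1$. Give $z,w$ arbitrary positive integer weights, and give $y$ weight zero. A pair of derivatives $\partial_z,\partial_w$ lowers the weight, whereas a pair $\partial_y,\partial_y$ does not. Comparing the terms of lowest possible weight in $\mathcal Lv=0$ shows that the lowest-weight part of $v(z,w,1)$ is a solution on $\mathbb C^2$. By Step 3 it is a pure power.

This holds for all weights, so the Newton polygon of $v(z,w,1)$ at the origin has no bounded edge. It therefore has a single vertex, which is $(a,0)$ or $(0,a)$ with $a\ge2$. This is the claim.

**Step 5. A real homogeneous solution $v$ of degree $m\ge2$ on $\mathbb C^3$ has no nonzero isotropic critical point.**

The real and imaginary parts of an isotropic vector are orthogonal and of equal length. After a real rotation and a scaling, we may thus assume that the critical point is $(z,w,y)=(1,0,0)$. Then $z^m$, $z^{m-1}y$ and $z^{m-1}w$ do not occur in $v$.

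Let $j$ be the largest value of $a-b$ among the monomials $z^aw^by^c$ of $v$. Since $v$ is real, $j\ge0$. The maps $(z,w,y)\mapsto(tz,w/t,y)$ are orthogonal. Hence
$$v_0=\lim_{t\to\infty}t^{-j}v(tz,w/t,y)=z^j\sum_bc_b(zw)^by^{N-2b},\qquad N=m-j,$$
is a nonzero solution.

The missing monomials exclude $N\le1$. For $N=2$ they force $v_0=c_0z^{m-2}y^2$, which contradicts Step 2. So $N\ge3$. Also $c_0\ne0$. Otherwise $zw$ would divide $v_0$ and $e$ would be critical for $v_0$, which contradicts Step 4.

Locally put $\rho=(zw+y^2)^{1/2}$ and $\xi=y/\rho$. Then $v_0=z^j\rho^NP(\xi)$, where $P(\xi)=\sum_bc_b(1-\xi^2)^b\xi^{N-2b}$. We have $P(\pm1)\ne0$ because $c_0\neq0$. Normalize $P$ to be monic, of degree $n\le N$. The coordinates satisfy
$$\nabla z\cdot\nabla z=\nabla\rho\cdot\nabla\xi=0,\quad\nabla\rho\cdot\nabla\rho=1,\quad\nabla z\cdot\nabla\rho=\frac z\rho,\quad\nabla z\cdot\nabla\xi=-\frac{\xi z}{\rho^2},\quad\nabla\xi\cdot\nabla\xi=\frac{1-\xi^2}{\rho^2}.$$
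By the last identity and Step 2, all roots of $P$ are simple.

Define the polynomials
$$\begin{aligned}S&=(m^2-j^2)P^2-2j\xi PP'+(1-\xi^2)P'^2,\\ G&=(1-\xi^2)P'-j\xi P,\\ \Lambda&=(1-\xi^2)P''-2(j+1)\xi P'+\big(m(m+1)-j(j+1)\big)P .\end{aligned}$$
Then $\nabla v_0\cdot\nabla v_0=z^{2j}\rho^{2N-2}S$ and $\Delta v_0=z^j\rho^{N-2}\Lambda$. Expanding gives
$$(1-\xi^2)S=G^2+(m^2-j^2-m^2\xi^2)P^2.\tag{16}$$
The quadratic in (16) has simple roots because $0\le j<m$. So it is not equal to $-(G/P)^2$, and $S\not\equiv0$. The equation $\mathcal Lv_0=0$ becomes
$$\alpha\,G\,\frac{S'}S+\Lambda+2\alpha\big((m^2-m-j^2)P-j\xi P'\big)=0.\tag{17}$$

*The degree of $S$.* Put $\nu=j+n\le m$. Divide (17) by $\xi^n$ and let $\xi\to\infty$. This gives
$$\alpha\nu\deg S=m(m+1)-\nu(\nu+1)+2\alpha(m^2-m-j\nu).\tag{18}$$
Suppose $\nu<m$. Then $S$ has leading term $(m^2-\nu^2)\xi^{2n}$, and $m^2-m-\nu^2\ge m-1>0$. Since $2\alpha>-1$, (18) yields
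$$0=m(m+1)-\nu(\nu+1)+2\alpha(m^2-m-\nu^2)>2m-\nu>0,$$
which is absurd. So $\nu=m$, and (18) gives $\deg S=2N-2\ge4$.

*The zeros of $S$.* Let $S(\xi_0)=0$. Then $S'/S$ has a pole at $\xi_0$, so (17) forces $G(\xi_0)=0$. If $\xi_0=\pm1$, this gives $j=0$, and then $S(\xi_0)=m^2P(\xi_0)^2\ne0$. So $\xi_0\ne\pm1$. If $P(\xi_0)=0$, then $G(\xi_0)=0$ makes $\xi_0$ a multiple root of $P$. So $P(\xi_0)\ne0$.

Now (16) shows that $m^2\xi_0^2=m^2-j^2$. It also shows that $\xi_0$ is a simple zero of $S$, because $G^2$ vanishes there to at least second order. Hence $\deg S\le2$, a contradiction.

**Step 6. Conclusion.**

Let $v$ be a real homogeneous solution of degree $m\ge2$. Suppose it has a non-isotropic critical point. A scaling and a complex orthogonal map move this point to $e$. By Step 4, $v$ is then divisible by the square of a linear form, so it has a complex plane of critical points. Every complex plane through the origin contains a nonzero isotropic vector. This contradicts Step 5.

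By Step 5 again, the origin is the only critical point of $v$. This contradicts Step 1. ∎

## 7. Proof of Theorem 1 and of (1)

Let $d\le3$. Theorem 3 also covers $d=2$, by adding a dummy variable. For $k=1$ we have $\kappa_T=0$, and there is nothing to prove. For $k\ge2$ the exponent $p=2$ is resonant. So assume $k\ge2$ and $p\ne2$.

**Lemma 10.** *Let $\mathcal Q=\mathbb P_r$ if $p$ is non-resonant, and $\mathcal Q=\{0\}$ otherwise. If $v\in\mathbb P_k$, $\delta_T(v)>0$ and $q\in\mathcal Q$, then*
$$a_T^{p-1}\lesssim\sup\Big\{\big|\langle q\zeta-A(\nabla v)\cdot\nabla\zeta\rangle_T\big|:\ \zeta\in C_c^\infty(\operatorname{int}T),\ \|\zeta\|_T\le1\Big\}.\tag{19}$$

*Proof.* We first show that no polynomial $v$ of degree $m\in[2,k]$ satisfies $-\operatorname{div}A(\nabla v)=q\in\mathcal Q$ in a ball. Suppose one does. By (5), $\Gamma^{\alpha-1}\mathcal Lv=-q$ at the points of the ball where $\Gamma>0$. Theorem 3, applied to the top-degree part of $v$, shows that $\mathcal Lv$ has degree exactly $3m-4$. Hence $q\ne0$, and so $p$ is non-resonant.

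Restrict to a generic line through the ball, with parameter $t$. Logarithmic differentiation gives the identity of rational functions
$$(\alpha-1)\frac{\Gamma'}\Gamma+\frac{(\mathcal Lv)'}{\mathcal Lv}=\frac{q'}q .$$
Multiply by $t$ and let $t\to\infty$. We obtain $(\alpha-1)(2m-2)+3m-4=\deg q$, that is, $(p-1)(m-1)=\deg q+1$. So $p$ is resonant, a contradiction.

Now rescale the inscribed ball of $T$ to the unit ball $B$. Normalize $v(0)=0$ and $\max_B|\nabla v|=1$. By norm equivalence $a_T\approx1$, and $\delta_T>0$ implies $\max_B|\nabla^2v|\ge c$ for some $c\gtrsim1$. The polynomials satisfying these three conditions on $B$ form a compact set of non-affine polynomials.

Consider the supremum of $|\int_B(q\zeta-A(\nabla v)\cdot\nabla\zeta)|$ over $\zeta\in C_c^\infty(B)$ with $\|\zeta\|_{W^{1,\infty}}\le1$. It is continuous in $(v,q)$, and it is positive by the first part of the proof. It tends to infinity with the norm of $q$, uniformly in $v$. It therefore has a positive lower bound. Scaling back gives (19). ∎

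Assume $\delta_T(v)>0$, since otherwise $\kappa_T(v)=0$. Write $a=a_T$, and note that $\kappa_T(v)\lesssim|T|a^p$. Inserting the equation for $u$ in (19) and multiplying by $|T|a$ gives
$$|T|a^p\lesssim\int_Ta\,h_T|f-q|+\int_Ta\,|A(\nabla u)-A(\nabla v)| .\tag{20}$$
By (4), $\varphi_{|\nabla v|}(a)\approx a^p$ on $T$. So Young's inequality with shift $|\nabla v|$ and (2) bound the last integral by $\varepsilon|T|a^p+C_\varepsilon D_T(u,v)$.

**Proof of Theorem 1.** Take $q=f_T$. Integration by parts in (19) gives $a^{p-1}\lesssim R_T(v)$. By (4), $\kappa_T(v)\lesssim\eta_T(v)^2$.

Next apply the same Young inequality to the first integral in (20), and absorb. Exchanging $|\nabla v|$ for $|\nabla u|$ then gives
$$\kappa_T(v)\lesssim\int_T\psi_{|\nabla v|}(h_T|f-f_T|)+D_T(u,v)\lesssim e_T(v).$$

Thus $\hat\eta_T\approx\eta_T$ and $\hat e_T\approx e_T$ on every element. So part (a), Lemmas 7–9 and (14) hold with $\eta$ and $e$. Section 5 uses no other properties of the estimator, so it also proves (b) and (c) for the algorithm driven by $\eta$. ∎

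**Proof of (1).** If $\chi_T=1$, take $q=0$ in (20). Then use $a\,h_T|f|\le\varepsilon a^p+C_\varepsilon(h_T|f|)^{p'}$ and absorb.

Let $\chi_T=0$. Since $b_T<a/2$, Markov's inequality gives two subsets of $T$, each of measure $\gtrsim|T|$, on which $|\nabla v|\ge0.95a$ and $|\nabla v|\le0.55a$, respectively. Since $\chi_T=0$, either $|\nabla u|\ge0.6a$ almost everywhere on $T$, or $|\nabla u|\le0.9a$ almost everywhere on $T$. So $|\nabla u-\nabla v|\ge a/20$ on one of the two sets. By (2) and (4), $|T|a^p\lesssim D_T(u,v)$. This completes the proof of Theorem 2. ∎

The restriction $d\le3$ entered only through Theorem 3. Hence Theorem 1 also holds for $d\ge4$ whenever Lewis's question has a positive answer up to degree $k$. By [L, T] this includes $k\le3$, and by [MS] it includes $p\ge d-1/13$.

## 8. Non-resonance cannot be dropped from Theorem 1

Let $p=4$, $\Omega=(-1,1)^2$, $k\ge8$ and $r\ge20$. Fix any mesh $\mathcal T$; constants in this section may depend on it. Put
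$$v=(1-x_1^2)(1-x_2^2)\big(|x|^2-\tfrac14\big)^2,\qquad f_0=-\operatorname{div}A(\nabla v)\in\mathbb P_{20}.$$
Let $B=\{|x|<\frac12\}$. Let $g\ne0$ be $\mathbf 1_B$ minus its elementwise $L^2$-projection onto $\mathbb P_{\max(k,r)}$. For $f=f_0+\varepsilon g$ we have $u_{\mathcal T}=v$, $f_T=f_0$ and $R_T(v)=0$. Since every $a_T$ is positive, $\eta(\mathcal T)^2\le C\varepsilon^2$.

For small $t>0$, let $\zeta$ be the radial function that equals $1$ for $|x|\le\frac12-\sqrt t$, vanishes outside $B$, and is linear in $|x|$ in between. The gradient of $t\zeta$ has modulus $\sqrt t$ on an annulus of area $O(\sqrt t)$ and vanishes elsewhere. On this annulus $|\nabla v|=O(\sqrt t)$. Also $\int g\zeta\to\|g\|_{L^2}^2>0$ as $t\to0$. Using $\int f_0\zeta=\int A(\nabla v)\cdot\nabla\zeta$, we get
$$J(v+t\zeta)-J(v)\le Ct^{5/2}-c\,\varepsilon t .$$
Choose $t$ to be a small multiple of $\varepsilon^{2/3}$. Then (3) gives $D(u,u_{\mathcal T})\ge c'\varepsilon^{5/3}$. Hence $D(u,u_{\mathcal T})/\eta(\mathcal T)^2\to\infty$ as $\varepsilon\to0$, so $\eta$ is not reliable.
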